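\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[hmargin=30mm,vmargin=27mm]{geometry}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\numberwithin{equation}{section}
\newcommand{\bG}{\mathbf G}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\RR}{\mathbf R}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\inv}{^{-1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title[Lattices, contractions and commensuration]{Lattices, contraction groups and commensurated subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Margulis--Zimmer conjecture for lattices in simple algebraic groups of rank at least two over non-Archimedean local fields of any characteristic: every commensurated subgroup is finite or of finite index. We also determine the commensurated subgroups of higher rank $S$-arithmetic groups without non-compact Archimedean factor, assuming in positive characteristic that no factor has rank one. The proof attaches to almost every point of a flag variety a closed contraction group in a completion of the lattice, and shows that its Haar measure scales too regularly to allow an exotic commensurated subgroup.
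\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A subgroup $\Lambda$ of a group $\Gamma$ is called \textbf{commensurated} if $\Lambda\cap\gamma\Lambda\gamma\inv$ has finite index in $\Lambda$ for all $\gamma\in\Gamma$. Normal subgroups are commensurated, and so is $\SL_n(\ZZ)$ in $\SL_n(\ZZ[1/p])$. By the normal subgroup theorem of Margulis, an infinite normal subgroup of an irreducible lattice of higher rank has finite index. In the late 1970s, Margulis and Zimmer conjectured that every infinite commensurated subgroup of such a lattice is arithmetic. The problem is formulated over all global fields by Shalom--Willis \cite{SW}. We solve it for lattices in totally disconnected groups, with one exception in positive characteristic.

\subsection{Commensurated subgroups of non-Archimedean lattices}

Our first result covers, for instance, all lattices in $\SL_n(\QQ_p)$ and in $\SL_n(\mathbf F_q(\!(t)\!))$ for $n\geq3$.

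\begin{thmintro}\label{thm:simple}
Let $F$ be a non-Archimedean local field, let $\bG$ be a simply connected, absolutely almost simple $F$-group of $F$-rank at least two, and let $\Gamma$ be a lattice in $G=\bG(F)$.

Then every commensurated subgroup of $\Gamma$ is finite or of finite index.
\end{thmintro}

Now let $k$ be a global field and $\bG$ a simply connected, absolutely almost simple $k$-group. Let $S$ be a finite set of places containing the Archimedean ones, and let $\mathcal O_S$ be the ring of $S$-integers. Write $G$ for the product of those groups $\bG(k_v)$, $v\in S$, which are not compact. We call them the \textbf{factors} of $G$.

\begin{thmintro}\label{thm:Sarith}
Assume that all factors of $G$ are non-Archimedean and that their ranks add up to at least two. If $k$ has positive characteristic, assume moreover that no factor has rank one. Let $\Gamma\leq\bG(k)$ be commensurable with $\bG(\mathcal O_S)$.

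Then every infinite commensurated subgroup of $\Gamma$ is commensurable with $\bG(\mathcal O_{S'})$ for some $S'\subseteq S$ containing the Archimedean places.
\end{thmintro}

Over a number field, this is the full conjecture, with $S$ finite, for the groups that are compact at infinity. Over a function field we leave open the case of a factor of rank one. Groups with a non-compact Archimedean factor are not treated here.

The conjecture was proved by Venkataramana \cite{Ven} for $\bG(\ZZ)$ when $\bG$ has $\QQ$-rank at least two, and by Shalom--Willis \cite{SW} for Chevalley groups over number fields. Shalom--Venkataramana--Willis \cite{SVW} recently proved it for all non-uniform irreducible lattices in real semisimple Lie groups of higher rank, with an extension to $S$-arithmetic groups. These are results about groups with many unipotent elements, whereas the lattices of $p$-adic groups are cocompact and have none. In the cocompact case, Fisher--Mj--van Limbeek \cite{FMvL} deal with commensurated subgroups which are normal in a lattice, and Brody--Fisher--Mj--van Limbeek \cite[\S7]{BFMvL} derive some cases of the conjecture from the Greenberg--Shalom hypothesis. We know of no earlier proof of Theorem~\ref{thm:simple} for any cocompact lattice.

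\subsection{Relation to contraction groups}

A commensurated subgroup $\Lambda\leq\Gamma$ yields a homomorphism $\rho$ with dense image from $\Gamma$ to a second countable totally disconnected locally compact group $H$, and a compact open subgroup $K\leq H$ with $\rho\inv(K)=\Lambda$. One takes the closures of $\Gamma$ and $\Lambda$ in $\mathrm{Sym}(\Gamma/\Lambda)$, see \cite[\S3]{SW}. The failure of $K$ to be normal is measured by
\[
\ell(h)=\log[K:K\cap hKh\inv].
\]
Let $\alpha\colon G\times G/\Gamma\to\Gamma$ be the cocycle defined by a suitable fundamental domain (see \S\ref{ss:cocycle}), and let $|\cdot|$ be a word length on $G$. The main step is the following.

\begin{thmintro}\label{thm:drift}
Let $G$ and $\Gamma$ be as in Theorem~\ref{thm:simple} or~\ref{thm:Sarith}. Assume that $\rho\inv(K)$ has unbounded image in every factor of $G$.

Then $\int_{G/\Gamma}\ell\big(\rho(\alpha(g,x))\big)\,dx=o(|g|)$ as $g\to\infty$ in $G$.
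\end{thmintro}

The assumption cannot be dropped, as the inclusion $\Gamma\to G$ shows. So the proof has to detect an infinite subgroup of $\Gamma$, which is negligible for the measure on $G/\Gamma$.

We start from an idea of Caprace--De Medts \cite{CDM}. In a group acting on a tree, with no algebraic structure given, they use the theory of Baumgartner--Willis \cite{BW} to make contraction groups play the part of root groups. The contraction group of a hyperbolic element depends only on one of its ends, so these groups form an equivariant family indexed by the boundary. We do the same in $H$, with the hyperbolic element replaced by a typical orbit of a singular element $a\in G$ on $G/\Gamma$. This gives an equivariant family of closed subgroups of $H$, indexed by a flag variety of $G$. In higher rank, the modulus of $a$ on these subgroups is cohomologous to a constant. On the other hand $\Lambda$ does not distort $K$ at all, so an orbit that follows an element of $\Lambda$ falls behind that constant rate. We show that so many orbits would fall behind that the constant must be zero.

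\subsection{Homomorphisms to totally disconnected groups}

Applying Theorem~\ref{thm:simple} to the preimage of a compact open subgroup gives the following dichotomy.

\begin{corintro}
Let $\Gamma$ be as in Theorem~\ref{thm:simple}. A homomorphism from $\Gamma$ to a totally disconnected locally compact group either has relatively compact image, or has finite kernel and discrete image. In particular, an action of $\Gamma$ on a connected locally finite graph has finite orbits or finite vertex stabilisers.
\end{corintro}

\section{From stationary sequences to contraction groups}

\subsection{Indices and moduli}

Let $H$ be a second countable totally disconnected locally compact group. For compact open subgroups $V,W$ put $d(V,W)=\log[V:V\cap W]$. This function satisfies the triangle inequality. Given a closed subgroup $Q\leq H$ with left Haar measure $\mu_Q$, put
\[
\beta_Q(V,W)=\log\frac{\mu_Q(Q\cap W)}{\mu_Q(Q\cap V)}=\log\frac{[Q\cap W:Q\cap V\cap W]}{[Q\cap V:Q\cap V\cap W]}.
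\]
Then $\beta_Q(V,V')+\beta_Q(V',W)=\beta_Q(V,W)$ and $-d(V,W)\leq\beta_Q(V,W)\leq d(W,V)$. Conjugating $Q$, $V$ and $W$ by the same element does not change $\beta_Q(V,W)$.

The index $[Q\cap W:Q\cap V\cap W]$ counts the cosets of $V\cap W$ in $W$ which meet $Q$, and these cosets are compact and open. Hence, if closed subgroups $Q_i$ decrease to $Q$, or increase to a dense subgroup of $Q$, then $\beta_{Q_i}(V,W)=\beta_Q(V,W)$ for all large $i$.

\subsection{The growth of the index is a modulus}

Baumgartner--Willis \cite{BW} express the scale of an automorphism as a modulus on the closure of a contraction group. Here is a version for random sequences. Its proof combines the first step of the tidying procedure \cite{Wil} with an averaging argument in the style of Karlsson--Ledrappier \cite{KL}.

\begin{prop}\label{prop:BW}
Let $T$ be a measure preserving transformation of a probability space $X$. Let $(V_n)_{n\geq0}$ be measurable maps from $X$ to the set of compact open subgroups of $H$, such that $V_{n+1}(x)=h(x)\inv V_n(Tx)h(x)$ for some map $h\colon X\to H$. Assume that $d(V_0,V_1)$ and $d(V_1,V_0)$ are integrable. Set $W_n=\bigcap_{j\geq n}V_j$, and let $D$ be the closure of $\bigcup_nW_n$. Then
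\[
\int\beta_D(V_0,V_1)=\lim_{n\to\infty}\frac1n\int d(V_n,V_0).
\]
\end{prop}

\begin{proof}
By additivity and stationarity,
\[
\int\log[W_n:W_n\cap V_0]=\sum_{j=0}^{n-1}\int\beta_{W_n}(V_j,V_{j+1})=\sum_{i=1}^n\int\beta_{W_i}(V_0,V_1).
\]
The terms of the last sum tend to $\int\beta_D(V_0,V_1)$ by dominated convergence. It remains to compare $\log[W_n:W_n\cap V_0]$ with $d(V_n,V_0)$.

Write $V_{i,j}=V_i\cap\dots\cap V_j$. As $W_0=W_n\cap V_{0,n}$, we have $[W_n\cap V_0:W_0]\leq[V_n\cap V_0:V_{0,n}]$. Therefore
\[
0\leq d(V_n,V_0)-\log[W_n:W_n\cap V_0]\leq\log[V_n:V_{0,n}]-\log[W_n:W_0].
\]
By stationarity, the integral of the right-hand side is
\[
\sum_{i=1}^n\int\big(\log[V_{1,i}:V_{0,i}]-\log[W_1:W_0]\big).
\]
The index $[V_{1,i}:V_{0,i}]$ counts the cosets of $V_0\cap V_1$ in $V_1$ which meet $V_{1,i}$, so it decreases to $[W_1:W_0]$. The terms of this sum thus tend to zero, and the sum is $o(n)$.
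\end{proof}

\section{The contraction groups of a lattice}\label{sec:contraction}

From now on $G$ and $\Gamma$ are as in Theorem~\ref{thm:simple} or~\ref{thm:Sarith}. Set $X=G/\Gamma$, with base point $x_0$ and invariant probability measure $\vol$. For a function $\varphi$ on $X$ we write $g^*\varphi(x)=\varphi(gx)$.

\subsection{Standard facts on the lattice}

The group $\Gamma$ is finitely generated and has finite abelianisation. It is Zariski dense in each factor, and dense in each factor if there are several. Each factor is ergodic on $X$. For these facts and the normal subgroup theorem, see \cite{Mar}. The word length of $\Gamma$ is comparable with $|\cdot|$ by \cite{LMR}. In characteristic zero, $X$ is compact.

Let $\pi_0$ be the representation of $G$ on the space $L^2_0(X)$ of functions of mean zero. No factor has almost invariant vectors in $\pi_0$. For factors of rank at least two, this is property (T). In characteristic zero it is Clozel's theorem \cite{Clo} for congruence lattices, and it passes to commensurable lattices by \cite[Lemma~3.1]{KM}. It follows that some tensor power $\pi_0^{\otimes q_0}$ is weakly contained in the regular representation of $G$, see \cite{CHH} and \cite[Chapter~5]{GN}.

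\subsection{Standard facts on the ambient group}

Let $M$ be the centraliser of a maximal split torus of $G$, and $M^+$ its dominant part. Let $C$ be a product of special maximal compact subgroups with $G=CM^+C$. We take $|\cdot|$ with respect to a compact symmetric generating set containing $C$.

Let $C_0\geq C_1\geq\cdots$ be the Moy--Prasad subgroups of $C$ of integral depth \cite{MP}, with the numbering shifted so that $C_0\cap\Gamma=1$, and so that $C_0$ acts freely on $X$ if $X$ is compact. They are normal in $C$, they are products over the factors, and $\log[C:C_r]=O(r+1)$. One has $gC_{r'}g\inv\leq C_r$ whenever $r'-r$ exceeds a fixed multiple of $|g|$. They have Iwahori factorisations, whence
\begin{equation}\label{eq:cosets}
C_0bC_0b'C_0=C_0bb'C_0\qquad(b,b'\in M^+).
\end{equation}
By \cite{CHH}, there is $\theta>0$ such that all $C_r$-invariant $\varphi,\varphi'\in L^2_0(X)$ satisfy
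\begin{equation}\label{eq:decay}
|\la g^*\varphi,\varphi'\ra|\leq \mathrm{const}\cdot[C:C_r]\,e^{-\theta|g|}\,\|\varphi\|\,\|\varphi'\|.
\end{equation}
In particular the $G$-action on $X$ is mixing.

For each simple root, choose a dominant element of the split torus of the corresponding factor, on which this root has absolute value $\neq1$ and the other simple roots are trivial. We call these elements \textbf{fundamental}. There are at least two of them, and every element of $M^+$ is at bounded distance from a product of their non-negative powers.

A fundamental element $a$ determines a maximal parabolic subgroup $P=LU$ of $G$, where $L$ centralises $a$ and $a^nua^{-n}\to1$ for $u\in U$. Let $U^-$ be the opposite unipotent radical, and use the subscript $r$ for intersections with $C_r$. Thus $C_r=P_rU_r^-$ and $P_r=L_rU_r$. For $b\in M^+$ we have $bU_rb\inv\leq U_r$ and $b\inv U^-_rb\leq U^-_r$, and
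\[
\Delta(b):=\log[C_0:C_0\cap b\inv C_0b]=\Delta_U(b)+\Delta_L(b),
\]
where $\Delta_U(b)=\log[U_0^-:b\inv U_0^-b]$ and $\Delta_L(b)=\log[L_0:L_0\cap b\inv L_0b]$. We have $\Delta_L(a)=0$, while $\Delta_L(a')>0$ for every other fundamental element $a'$. The function $\Delta_U$ extends to a continuous homomorphism $P\to\RR$, and every such homomorphism is a multiple of it.

In a unitary representation of $L$, let $E$ be the average over $L_0$ and set $T_b=Eb^*E$. Let $\tau_b$ be the norm of $T_b$ in the regular representation of $L$. Harish-Chandra's estimate \cite[II.1]{Wal} gives
\begin{equation}\label{eq:HC}
\tau_b^2\leq(2+|b|)^{O(1)}e^{-\Delta_L(b)}\qquad(b\in M^+).
\end{equation}
Weak containment in the regular representation passes to closed subgroups and to tensor products. Together with the spectral transfer principle \cite{Nev}, this gives
\begin{equation}\label{eq:tensor}
\|T_b\|_{\pi_0^{\otimes i}}\leq\tau_b\quad(i\geq q_0),\qquad \|T_b\|_{\pi_0^{\otimes i}}\leq\tau_b^{1/2q_0}\quad(i\geq1).
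\end{equation}

\subsection{The cocycle and its drift}\label{ss:cocycle}

Set $B=C_0x_0$. Let $X_r$ be the set of points of $X$ with trivial stabiliser in $C_r$, and $X_{-1}=\varnothing$. For each $C_r$-orbit in $X_r\setminus X_{r-1}$, choose a shortest $g\in G$ with $gx_0$ in that orbit, and put $s(g'gx_0)=g'g$ for $g'\in C_r$. This defines a section $s\colon X\to G$ with $s(B)=C_0$, and a cocycle
\[
\alpha(g,x)=s(gx)\inv g\,s(x)\in\Gamma.
\]
By construction $\alpha(g,x)=1$ for $g\in C_r$ and $x\in X_r$.

Applying \eqref{eq:decay} to $B$ and a $C$-invariant set disjoint from $gB$, we see that $\vol\{|s|>t\}$ decays exponentially in $t$. If $x\notin X_r$, then $s(x)\inv C_rs(x)$ meets $\Gamma$ non-trivially, so it is not contained in $C_0$. Hence $|s(x)|$ is at least a fixed multiple of $r$, and $\vol(X\setminus X_r)$ decays exponentially in $r$.

Fix a homomorphism $\rho\colon\Gamma\to H$ with dense image and a compact open subgroup $K\leq H$. We omit $\rho$ from the notation. As $\Gamma$ has finite abelianisation, $H$ is unimodular. So $\ell$ is symmetric and subadditive. By \cite{LMR},
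\[
\ell(\alpha(g,x))=O\big(1+|g|+|s(x)|+|s(gx)|\big).
\]
Thus $\ell(\alpha(g,\cdot))$ is bounded in $L^2(X)$ when $g$ stays in a compact set, and tends to $0$ in $L^2(X)$ as $g\to1$. The \textbf{drift} of a fundamental element $a$ is
\[
\lambda(a)=\lim_{n\to\infty}\frac1n\int\ell(\alpha(a^n,x))\,dx.
\]

\subsection{Contraction groups are equivariant}

Put $K_g(x)=\alpha(g,x)\inv K\alpha(g,x)$. For a map $Q$ from $X$ to the set of subgroups of $H$, put $g^*Q(x)=\alpha(g,x)\inv Q(gx)\alpha(g,x)$, so that $g^*K_{g'}=K_{g'g}$.

\begin{prop}\label{prop:Q}
Let $a$ be a fundamental element, with parabolic subgroup $P$. There is a measurable map $Q$ from $X$ to the Chabauty space of $H$, whose values are amenable, such that $p^*Q=Q$ almost everywhere for each $p\in P$, and $\int\beta_Q(K,K_a)=\lambda(a)$.
\end{prop}

\begin{proof}
Given a non-empty finite set $F\subset L$, let $V_n=\bigcap_{l\in F}K_{la^n}$, and let $D_F$ be the group $D$ of Proposition~\ref{prop:BW}. It is amenable, being the closure of an increasing union of compact groups. The integrals of $d(V_n,K_{a^n})$ and $d(K_{a^n},V_n)$ are finite and independent of $n$, so $\int\beta_{D_F}(V_0,V_1)=\lambda(a)$. Since $a^*D_F=D_F$, the difference $\beta_{D_F}(V_0,V_1)-\beta_{D_F}(K,K_a)$ is $a^*\varphi-\varphi$, for the integrable function $\varphi=\beta_{D_F}(K,V_0)$. Hence $\int\beta_{D_F}(K,K_a)=\lambda(a)$.

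For $l\in L$ we have $l^*D_F=D_{Fl}$. For $u\in U$ and $l\in F$, write $la^nu=u_nla^n$. Then $u_n\in C_{r_n}$ for large $n$, with $r_n$ growing linearly. By the Borel--Cantelli lemma, almost every $x$ satisfies $\alpha(u_n,la^nx)=1$, hence $K_{la^nu}(x)=K_{la^n}(x)$, for all large $n$. Thus $u^*D_F=D_F$.

Let $Q=\bigcap_FD_F$, where $F$ runs over the finite subsets of a countable dense subgroup of $L$. Then $p^*Q=Q$ for a dense set of $p\in P$. This extends to all $p\in P$, since $p\mapsto p^*Q$ is continuous for convergence in measure. Finally $Q$ is the limit of a decreasing sequence of groups $D_F$, so the last assertion follows by dominated convergence.
\end{proof}

\subsection{The modulus is cohomologous to a constant}

The higher rank assumption enters here, through the centraliser of $a$.

\begin{prop}\label{prop:f}
Let $a$ be a fundamental element and $c=\lambda(a)/\Delta(a)$. There is a real function $f\in L^2_0(X)$ such that, for each $p\in P$ and almost every $x$,
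\begin{equation}\label{eq:f}
\big|\,c\Delta_U(p)+f(px)-f(x)\,\big|\leq\ell(\alpha(p,x)).
\end{equation}
In particular, the restriction of $f$ to $B$ is $P_0$-invariant.
\end{prop}

\begin{proof}
Set $J(p)=\beta_Q(K,K_p)$. Then $|J(p)|\leq\ell(\alpha(p,\cdot))$, and the invariance of $Q$ gives $J(pp')=p'^*J(p)+J(p')$. So $p\mapsto\int J(p)$ is a continuous homomorphism. It takes the value $\lambda(a)$ at $a$, hence equals $c\Delta_U$. Thus $j(p)=J(p)-c\Delta_U(p)$ is a continuous cocycle with values in $L^2_0(X)$, and it suffices to show that it is a coboundary.

By \eqref{eq:HC} and \eqref{eq:tensor}, a large power $z$ of another fundamental element has $\|T_z\|<1$ on $L^2_0(X)$. For $l\in L$, the relation $la=al$ gives $(l^*-1)j(a)=(a^*-1)j(l)$. Averaging over $L_0zL_0$, we get $(T_z-1)j(a)=(a^*-1)\varphi$ for some $\varphi\in L^2_0(X)$. Hence $j(a)=a^*f-f$, with $f=(T_z-1)\inv\varphi$.

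The cocycle $j'(p)=j(p)-p^*f+f$ vanishes at $a$. For $l\in L$ the function $j'(l)$ is therefore $a$-invariant, hence zero. For $u\in U$ we have $\|j'(u)\|=\|j'(a^nua^{-n})\|\to0$. So $j'=0$.
\end{proof}

\section{Vanishing of the drift}

In this section $a$ is a fundamental element for which $c=\lambda(a)/\Delta(a)$ is \emph{maximal}, and $f$ is given by Proposition~\ref{prop:f}. We shall construct probability densities $\psi$ which are bounded in $L^2(X)$, but for which $\int f\psi$ is unbounded unless $c=0$.

\subsection{Random products on the flag variety}

Let $Y=P\backslash PC_0$, an open subset of $P\backslash G$, with the $C$-invariant measure normalised to have mass $\vol(B)$. We identify $Y$ with $P_0\backslash C_0$, and functions on $Y$ with $P_0$-invariant functions on $X$ supported in $B$. A \textbf{density} is a bounded non-negative such function of integral one.

For $b\in M^+$ and $\gamma\in\Gamma\cap C_0bC_0$, set
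\[
O_\gamma=\{gx_0\mid g\in C_0,\ bg\in C_0\gamma\},\qquad w_\gamma=e^{\Delta(b)}\one_{O_\gamma}.
\]
For fixed $b$, the sets $O_\gamma$ partition $B\cap b\inv B$, and $\alpha(b,\cdot)=\gamma$ on $O_\gamma$.

\begin{lem}\label{lem:push}
Right multiplication by $\gamma$ maps $Y$ into itself and multiplies the measure by $e^{-\Delta_U(b)}$. It pushes a density $\varphi$ forward to $R_\gamma\varphi=E(w_\gamma\cdot b^*\varphi)$. Moreover
\begin{equation}\label{eq:gain}
\int f\,R_\gamma\varphi\geq\int f\varphi+c\Delta_U(b)-\ell(\gamma).
\end{equation}
\end{lem}

\begin{proof}
Write $\gamma=g_1bg_2$ with $g_1,g_2\in C_0$. The group $C_0$ preserves $Y$ and its measure. In the coordinates $u\mapsto Pu$, $u\in U_0^-$, the element $b$ acts by $u\mapsto b\inv ub$. This proves the first assertion.

The set $O_\gamma=(C_0\cap b\inv C_0b)g_2x_0$ has volume $e^{-\Delta(b)}\vol(B)$. For $gx_0\in O_\gamma$, put $g'=bg\gamma\inv\in C_0$. Then $bgx_0=g'x_0$ and $Pg=Pg'\gamma$. If $gx_0$ is uniformly distributed in $O_\gamma$, then $g'$ is uniformly distributed in $(C_0\cap bC_0b\inv)g_1\inv$. As $C_0\cap bC_0b\inv$ contains $U_0^-$, the point $Pg'$ is uniformly distributed in $Y$. Hence, for functions $\chi,\varphi$ on $Y$,
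\begin{equation}\label{eq:push}
\int_X\chi\cdot w_\gamma\cdot b^*\varphi=\int_Y\chi(y\gamma)\varphi(y)\,dy.
\end{equation}
Since $w_\gamma\cdot b^*\varphi$ is $U_0$-invariant, its average over $L_0$ is a function on $Y$. This proves the second assertion.

Finally $\int fR_\gamma\varphi=\int f\cdot w_\gamma\cdot b^*\varphi$, and $f\geq b^*f+c\Delta_U(b)-\ell(\gamma)$ on $O_\gamma$ by \eqref{eq:f}. Applying \eqref{eq:push} with $\chi=1$ to $f\varphi$ and to $\varphi$ gives \eqref{eq:gain}.
\end{proof}

For a probability measure $\Theta$ on $\Gamma\cap C_0bC_0$, write $R_\Theta=\sum\Theta(\gamma)R_\gamma$. We first consider the uniform measure $\Theta_b$. Put $\kappa_b=\vol(B\cap b\inv B)/\vol(B)$. Since the sets $O_\gamma$ partition $B\cap b\inv B$, we have
\begin{equation}\label{eq:shell}
R_{\Theta_b}\varphi=\kappa_b\inv\,\one_B\cdot T_b\varphi,
\end{equation}
and the mean of $\ell$ under $\Theta_b$ is the mean of $\ell(\alpha(b,\cdot))$ over $B\cap b\inv B$. Let $b=a'^t$, with $a'$ fundamental and $t\to\infty$. Then $\kappa_b\to\vol(B)$ by mixing. The subadditive ergodic theorem in $L^1$ shows that the mean of $\ell$ under $\Theta_b$ is $t\lambda(a')+o(t)$, which is at most $c\Delta(b)+o(t)$ by the choice of $a$. So \eqref{eq:gain} gives, for every density $\varphi$,
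\begin{equation}\label{eq:loss}
\int f\,R_{\Theta_b}\varphi\geq\int f\varphi-c\Delta_L(b)-o(t),
\end{equation}
with an error term independent of $\varphi$. In particular, powers of $a$ lose only $o(t)$.

\subsection{Many elements of bounded length}

This is the only place in this section where the commensurated subgroup is used.

\begin{lem}\label{lem:Theta}
Assume that $\Lambda=\rho\inv(K)$ is unbounded in the factor containing $a$. Then there is $\eta>0$ with the following property. For all large $n$, there are $b\in M^+$ with $|b|=O(n)$ and a probability measure $\Theta$ on $\Gamma\cap C_0bC_0$ such that $\ell=O(1)$ on the support of $\Theta$, and
\[
\|R_\Theta\one_B\|^2\leq e^{\Delta_U(b)-\eta n}\vol(B).
\]
In particular $\Delta_U(b)\geq\eta n$.
\end{lem}

\begin{proof}
The group $\Lambda$ is infinite and commensurated by $\Gamma$. So the identity component of its Zariski closure in the factor containing $a$ is non-trivial and normal, and $\Lambda$ is Zariski dense in that factor. Being unbounded there, it preserves no probability measure on $P\backslash G$. Indeed, by Furstenberg's lemma \cite[\S3.2]{Zim} such a measure would be supported on a proper subvariety, and the Zariski closure of its support would be invariant.

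Hence $\Lambda$ has no almost invariant vectors in the quasi-regular representation $\pi_P$ on $L^2(P\backslash G)$. Choose a finitely supported symmetric probability measure $\mu$ on $\Lambda$ with $\|\pi_P(\mu)\|=e^{-\eta}<1$. The support of $\mu^{*n}$ meets $n^{O(1)}$ double cosets of $C_0$, so one of them has mass at least $n^{-O(1)}$. Write it as $C_0g_1b'g_2C_0$, with $g_1,g_2\in C$ and $b'\in M^+$, and let $\mu_n$ be $\mu^{*n}$ conditioned on it. As $\pi_P$ preserves positivity, $\|\pi_P(\mu_n)\|\leq n^{O(1)}e^{-\eta n}$.

By mixing, there is $b_0\in M^+$ such that $\Gamma$ meets $gC_0b_0C_0g'$ for all $g,g'\in C$. Choose $\gamma_1\in\Gamma\cap C_0b_0C_0g_1\inv$ and $\gamma_2\in\Gamma\cap g_2\inv C_0b_0C_0$. These elements range over a finite set as $n$ varies. Let $\Theta$ be the image of $\mu_n$ under $\gamma\mapsto\gamma_1\gamma\gamma_2$. By \eqref{eq:cosets} it is supported in $C_0bC_0$ with $b=b_0b'b_0$. Since $\ell$ vanishes on $\Lambda$, it is $O(1)$ on the support of $\Theta$.

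By Lemma~\ref{lem:push}, the operator $R_\gamma$ is $e^{\Delta_U(b)/2}$ times the unitary operator by which $\gamma$ translates functions on $P\backslash G$. This gives the inequality. The last assertion follows, because $R_\Theta\one_B$ is supported in $B$ and has integral $\vol(B)$.
\end{proof}

\subsection{Independence of distant segments}

\begin{lem}\label{lem:mix}
There is a constant $m_0$ with the following property. Let $\varphi_1,\varphi_2$ be bounded non-negative functions supported in $B$, invariant under $C_r$ and $P_r$ respectively. If $m\geq m_0(r+1)$, then
\[
\int\varphi_1\cdot(a^m)^*\varphi_2\leq2\int\varphi_1\int\varphi_2.
\]
\end{lem}

\begin{proof}
Since $a^{-m}U_r^-a^m\leq U_r^-$, both sides are unchanged if $\varphi_2$ is replaced by its average over $U_r^-$. As $C_r=P_rU_r^-$, this average is $C_r$-invariant. A non-negative $C_r$-invariant function $\varphi$ supported in $B$ satisfies $\|\varphi\|\leq\vol(C_rx_0)^{-1/2}\int\varphi$. So \eqref{eq:decay} bounds the relative error by $e^{O(r+1)}e^{-\theta|a^m|}$.
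\end{proof}

\subsection{Proof of Theorem~\ref{thm:drift}}

By subadditivity and the Cartan decomposition, it suffices to show that $c=0$.

We shall concatenate $q$ segments given by Lemma~\ref{lem:Theta}, separated by powers of $a$, and then spread the result by a power of another fundamental element. The spreading has to be as efficient as in the regular representation of $L$. This need not hold in $\pi_0$, but the $q$ segments behave as a vector of a $q$-fold tensor product. Passing to tensor powers to reach the regular representation is a device from \cite{CHH}.

\medskip\noindent\emph{The construction.}
Let $\eta$, $b$ and $\Theta$ be as in Lemma~\ref{lem:Theta}, and choose $c_1$ with $\Delta(b)\leq c_1n$ for all large $n$. Fix an integer $q>4q_0^2c_1/\eta$. From now on $n\to\infty$, and implied constants may depend on $q$. Fix a fundamental element $a'\neq a$, and choose $z=a'^t$ with
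\begin{equation}\label{eq:z}
\Delta_L(z)=q\big(\Delta_U(b)-\eta n/2\big)+O(1).
\end{equation}
Then $\Delta_L(z)\geq q\eta n/2-O(1)$ and $t=O(n)$. Let $m$ be a large fixed multiple of $n$, specified below. Define densities
\[
\psi_0=\one_B/\vol(B),\qquad\psi_{i+1}=R_\Theta R_{\Theta_{a^m}}\psi_i,\qquad\psi=R_{\Theta_z}\psi_q.
\]
By \eqref{eq:gain}, \eqref{eq:loss} and \eqref{eq:z},
\begin{equation}\label{eq:large}
\int f\psi\geq qc\Delta_U(b)-c\Delta_L(z)-o(n)=cq\eta n/2-o(n).
\end{equation}
We claim that $\|\psi\|=O(1)$. As $f\in L^2(X)$, this will force $c=0$. By \eqref{eq:shell}, it suffices to prove that $\|T_z\psi_q\|=O(1)$.

\medskip\noindent\emph{Comparison with a tensor product.}
Put $w=\sum\Theta(\gamma)w_\gamma$ and $\kappa=\kappa_{a^m}$. The function $w$ is supported in $B\cap b\inv B$ and is invariant under $C_0\cap b\inv C_0b$. It satisfies $\int w\leq1$, $\|w\|^2\leq e^{\Delta(b)}$ and $Ew=R_\Theta\one_B$. Since $a$ centralises $L$, Lemma~\ref{lem:push} and \eqref{eq:shell} give
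\[
\psi_{i+1}=\kappa\inv E\big(w\cdot(a^mb)^*\psi_i\big).
\]
Define vectors $\Psi_i\in L^2(X)^{\otimes i}$, on which $L$ acts diagonally, by
\[
\Psi_0=1,\qquad\Psi_{i+1}=E(w\otimes b^*\Psi_i).
\]
For $l\in L$, let $\mathbb E$ denote the average over $l'\in L_0lL_0$, and write $l''=bl'b\inv$. Then
\begin{align}
\la l^*\psi_{i+1},\psi_{i+1}\ra&=\kappa^{-2}\,\mathbb E\int(l'^*w\cdot w)\cdot(a^mb)^*(l''^*\psi_i\cdot\psi_i),\label{eq:rec1}\\
\la l^*\Psi_{i+1},\Psi_{i+1}\ra&=\mathbb E\,\la l'^*w,w\ra\la l''^*\Psi_i,\Psi_i\ra.\label{eq:rec2}
\end{align}
The functions $(b\inv)^*(l'^*w\cdot w)$ and $l''^*\psi_i\cdot\psi_i$ are supported in $B$. If $|l|=O(n)$, they are invariant under $C_r$ and $P_r$ respectively, for some $r=O(n)$. So for $m\geq m_0(r+1)$, Lemma~\ref{lem:mix} bounds the integral in \eqref{eq:rec1} by $2\la l'^*w,w\ra\la l''^*\psi_i,\psi_i\ra$.

Start with $|l|\leq2|z|+O(1)$ and apply this $q$ times. Each step increases the length of $l$ by $O(n)$, so one choice of $m=O(n)$ serves for all steps. Comparing with \eqref{eq:rec2}, we obtain
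\[
\la l^*\psi_q,\psi_q\ra\leq\vol(B)\inv(2\kappa^{-2})^q\la l^*\Psi_q,\Psi_q\ra.
\]
The squared norms of $T_z\psi_q$ and $T_z\Psi_q$ are averages of these two coefficients against the same measure, supported on such elements $l$. Hence $\|T_z\psi_q\|=O(\|T_z\Psi_q\|)$.

\medskip\noindent\emph{The estimate in the tensor product.}
Take $l=1$ in \eqref{eq:rec2}. Since $\la l'^*w,w\ra\geq0$, we get $\|\Psi_{i+1}\|\leq\|Ew\|\,\|\Psi_i\|$. So by Lemma~\ref{lem:Theta},
\[
\|\Psi_q\|^2\leq e^{q(\Delta_U(b)-\eta n)}.
\]
Writing $L^2(X)=\mathbf C\oplus L^2_0(X)$, decompose $L^2(X)^{\otimes q}$ as the sum of the representations $\pi_0^{\otimes I}$, for $I\subseteq\{1,\dots,q\}$. The vector $\Psi_q$ is an average of tensor products of translates of $w$, so its $I$-component has norm at most $\|w\|^{|I|}$. We treat the cases $I=\varnothing$, $0<|I|<q_0$ and $|I|\geq q_0$ separately. By \eqref{eq:tensor},
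\[
\|T_z\Psi_q\|^2\leq1+2^q\,\tau_z^{1/q_0}e^{q_0c_1n}+\tau_z^2\,e^{q(\Delta_U(b)-\eta n)}.
\]
By \eqref{eq:HC} and \eqref{eq:z}, the last term is at most $n^{O(1)}e^{-q\eta n/2}$. The middle term is at most $n^{O(1)}\exp(q_0c_1n-q\eta n/4q_0)$, which tends to zero by the choice of $q$. This proves the claim, and \eqref{eq:large} yields $c=0$.\qed

\section{Subgroups which are unbounded in every factor}

The goal of this section is the following.

\begin{thm}\label{thm:unbounded}
Let $G$ and $\Gamma$ be as in Theorem~\ref{thm:simple} or~\ref{thm:Sarith}. A commensurated subgroup $\Lambda\leq\Gamma$ which is unbounded in every factor of $G$ has finite index.
\end{thm}

Theorem~\ref{thm:simple} follows, since an infinite subgroup of a lattice is unbounded. Two lemmas are needed for the case where $G$ does not have property (T).

\subsection{Uniform growth in products}

\begin{lem}\label{lem:uniform}
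Assume that $X$ is compact and that $G$ has at least two factors. Let $G_1$ be a factor all of whose fundamental elements have drift zero. Then $\sup_x\ell(\alpha(g,x))=o(|g|)$ as $g\to\infty$ in $G_1$.
\end{lem}

\begin{proof}
The cocycle $\alpha$ takes finitely many values when $g$ stays in a compact set. So it suffices to treat powers of a fundamental element $a\in G_1$.

Fix $t$. The function $\varphi=\ell(\alpha(a^t,\cdot))$ is invariant under some $C_r$. Let $G_2$ be another factor. Averaging over a double coset of $C_r\cap G_2$ in $G_2$ preserves the finite-dimensional space of $C_r$-invariant functions. By \eqref{eq:decay}, a distant double coset therefore provides a compactly supported probability measure $\nu$ on $G_2$ with $\int\varphi(gx)\,d\nu(g)\leq\int\varphi+1$ for all $x$. For $g$ in the support of $\nu$, the relation $ga=ag$ gives
\[
\ell(\alpha(a^{tn},x))\leq\ell(\alpha(a^{tn},gx))+O(1)\leq\sum_{i=0}^{n-1}\varphi(ga^{ti}x)+O(1),
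\]
uniformly in $n$ and $x$. Integrating in $g$, we get $\sup_x\ell(\alpha(a^{tn},x))\leq n(\int\varphi+1)+O(1)$. The result follows, since $\int\varphi=o(t)$.
\end{proof}

\subsection{Property (T) for the completion}

The following use of Shalom's work \cite{Sha} is modelled on \cite{CS}.

\begin{lem}\label{lem:T}
Assume that $X$ is compact, that $G$ has at least two factors, and that $\Lambda=\rho\inv(K)$ is unbounded in each of them. Then $H$ has property (T).
\end{lem}

\begin{proof}
The group $H$ is compactly generated. If it does not have property (T), then by \cite[Theorem~6.1]{Sha} it has a unitary representation $\sigma$ with $\overline{H^1}(H,\sigma)\neq0$.

We first show that $\overline{H^1}(\Gamma,\sigma)\neq0$. Let $F$ be a finite symmetric generating set of $\Gamma$. Let $\Lambda'$ be a normal subgroup of finite index in $\Lambda$ contained in $\gamma\Lambda\gamma\inv$ for all $\gamma\in F$, and let $R\ni1$ be a transversal of $\Lambda/\Lambda'$. Let $\mu$ be the law of $r\gamma r'^{-1}$, with $r,r'\in R$ and $\gamma\in F$ uniform and independent. It is symmetric and generating, and its image in $H/K$ is $K$-invariant.

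The cocycles $\omega$ of $H$ which vanish on $K$ form a Hilbert space for $\|\omega\|^2=\sum\mu(\gamma)\|\omega(\gamma)\|^2$, and they represent all cohomology classes. So one of them, say $\omega\neq0$, is orthogonal to the coboundaries of all $K$-fixed vectors. For any vector $v$ we have
\[
\sum\mu(\gamma)\la\omega(\gamma),\sigma(\gamma)v-v\ra=-2\Big\la\sum\mu(\gamma)\omega(\gamma),\,v\Big\ra.
\]
The vector $\sum\mu(\gamma)\omega(\gamma)$ is $K$-fixed, hence zero. Thus $\omega$ is orthogonal to all coboundaries of $\Gamma$, and $\overline{H^1}(\Gamma,\sigma)\neq0$.

As $\Gamma$ has finite abelianisation, \cite[Theorem~4.1]{Sha} now gives a closed $\Gamma$-invariant subspace on which $\Gamma$ acts through a non-trivial continuous representation of one factor $G_1$. This subspace is $H$-invariant, so the vectors fixed by some open subgroup of $K$ are dense in it. Each of them is fixed by a subgroup of finite index in $\Lambda$, which is unbounded in $G_1$. By the Howe--Moore theorem it is fixed by $G_1$, a contradiction.
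\end{proof}

\subsection{From sublinear growth to normal subgroups}

Deducing boundedness from slow growth by means of property (T) is in the spirit of \cite{BFH}.

\begin{proof}[Proof of Theorem~\ref{thm:unbounded}]
Let $H$ and $K$ be associated with $\Lambda$ as in the introduction. By Theorem~\ref{thm:drift}, all drifts vanish. Let $\pi$ be the unitary representation of $H$ on $L^2(H)$ by conjugation, and let $\xi$ be the normalised indicator function of $K$. Then $\la\pi(h)\xi,\xi\ra=e^{-\ell(h)}$. We claim that $\pi$ has a non-zero $\Gamma$-invariant vector.

Assume first that $G$ has property (T). Let $\Pi$ be the representation of $G$ on $L^2(X,L^2(H))$ induced from $\pi|_\Gamma$, and view $\xi$ as a constant function on $X$. By Jensen's inequality and Theorem~\ref{thm:drift},
\[
\la\Pi(g)\xi,\xi\ra=\int e^{-\ell(\alpha(g,x))}\,dx\geq e^{-o(|g|)}.
\]
If $\nu$ is the uniform measure on a compact symmetric generating neighbourhood of $1$, it follows that $\la\Pi(\nu)^n\xi,\xi\ra\geq e^{-o(n)}$. So $\Pi$ has almost invariant vectors, hence a non-zero invariant vector, and the claim follows.

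Otherwise some factor has rank one. Then the characteristic is zero, $X$ is compact, and there are at least two factors. As $\alpha(\gamma,x_0)=\gamma$, Lemma~\ref{lem:uniform} gives $\ell(\gamma)=o(|\gamma|)$ on $\Gamma$. Choose a finite generating set $F$ of $\Gamma$ with $KFK=FK$. Then $(KFK)^n=F^nK$, so $\ell$ is also sublinear in the word length of $H$. The preceding argument, applied to $H$, shows that $\pi$ has almost invariant vectors. The claim now follows from Lemma~\ref{lem:T}.

For $h_1,h_2\in H$, the set $hh_1Kh\inv\cap h_2K$ is empty or a coset of $hKh\inv\cap K$. Therefore all coefficients of $\pi$ tend to zero as $\ell(h)\to\infty$. By the claim, $\ell(\gamma)=\log[\Lambda:\Lambda\cap\gamma\Lambda\gamma\inv]$ is bounded on $\Gamma$. By Bergman--Lenstra \cite{BL}, this implies that $\Lambda$ is commensurable with a normal subgroup of $\Gamma$. That subgroup is infinite, so it has finite index by the normal subgroup theorem.
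\end{proof}

\section{Factors of rank one}

To prove Theorem~\ref{thm:Sarith}, it remains to consider subgroups which are unbounded in a single factor of rank one.

\begin{thm}\label{thm:rankone}
Let $k$ be a number field, and let $G=G_1\times G_2$ and $\Gamma$ be as in Theorem~\ref{thm:Sarith}, with $G_1$ of rank one. Let $\Lambda\leq\Gamma$ be an infinite commensurated subgroup which is bounded in $G_2$.

Then $\Lambda$ projects to a lattice in $G_1$.
\end{thm}

We first fix the notation for the proof. Let $p$ be the residue characteristic of $G_2$. The closure $K_2$ of $\Lambda$ in $G_2$ is an infinite compact $p$-adic Lie group. Its Lie algebra is normalised by the dense subgroup $\Gamma$, and the Lie algebra of $G_2$ is simple over $\QQ_p$. So $K_2$ is open. The group $\Gamma_0=\Gamma\cap(G_1\times K_2)$ is a cocompact lattice in $G_1$.

Let $H$ be the closure of $\Gamma$ in $\mathrm{Sym}(\Gamma/\Lambda)\times G_2$. The closure $K$ of $\Lambda$ in $H$ is compact and open. The projection $\pr\colon H\to G_2$ is open and surjective; let $N$ be its kernel. The finitely generated group $\Gamma_0$ is dense in the open subgroup $NK$. So $N$ is compactly generated, and $[\Gamma_0:\Lambda]=[NK:K]$. We have to show that $N$ is compact.

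\subsection{The centraliser of the kernel}

The next lemma applies to $H/R$ and $N/R$, for any closed normal subgroup $R$ of $H$ contained in $N$. We keep the letters $H$, $K$ and $N$ for these quotients.

\begin{lem}\label{lem:central}
Assume that $N$ has no non-trivial compact normal subgroup, and that its centraliser $Z$ in $H$ has infinite image in $G_2$. Then $N=1$.
\end{lem}

\begin{proof}
The group $G_2$ is perfect and abstractly simple modulo its finite centre, so $H=ZN$. The preimage of the open subgroup $KZ$ in $\Gamma$ is commensurated. It is dense in $G_2$, and it contains $\Lambda$, which is unbounded in $G_1$. By Theorem~\ref{thm:unbounded} it has finite index. Hence $H/Z\cong N/(N\cap Z)$ is compact.

So $N$ has cocompact centre, and $[N,N]$ is relatively compact \cite{GM}, hence trivial. Being compactly generated, abelian and without non-trivial compact subgroup, $N$ is isomorphic to $\ZZ^d$. It is central in $H=ZN$.

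The group $H$ acts on the Bruhat--Tits building of $G_2$ with a chamber as strict fundamental domain. It is thus the direct limit of the stabilisers of the faces of that chamber. Each stabiliser is a central extension of a compact group by $N$. By the transfer, the inclusion $N\to\RR^d$ extends uniquely to a continuous homomorphism on it. These extensions define a continuous homomorphism $H\to\RR^d$. It vanishes on the dense subgroup $\Gamma$, so $d=0$.
\end{proof}

\subsection{The kernel is amenable}

\begin{lem}\label{lem:amenable}
The group $N$ is amenable.
\end{lem}

\begin{proof}
We divide by the amenable radical of $N$ and show that $N$ becomes trivial. Let $a\in G_2$ be fundamental, and let $Q$ be given by Proposition~\ref{prop:Q}. Since $H$ maps onto $G_2$, we have $\lambda(a)\geq\Delta(a)>0$. The order of $Q(x)$ is almost surely constant by ergodicity. If it were finite, $\beta_Q(K,K_a)$ would be the coboundary of a bounded function. So $Q(x)$ is infinite.

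For $g=s(x)\gamma$ put $Q_g=\gamma\inv Q(x)\gamma$. Then $Q_{g\gamma}=\gamma\inv Q_g\gamma$ for all $\gamma\in\Gamma$, and $Q_g$ depends only on the point $Pg$ of $P\backslash G$, which is a flag variety of $G_2$. Given $n\in N$, choose $\gamma_i\in\Gamma$ converging to $n$ in $H$. Then $\gamma_i\to1$ in $G_2$, so $Q_{g\gamma_i}\to Q_g$ in measure. Hence $n\inv Q_gn=Q_g$ almost everywhere.

As $N$ is separable, it normalises almost every $Q_g$. Then $Q_g\cap N$ is an amenable closed normal subgroup of $N$, hence is trivial. It follows that $Q_g$ centralises $N$ and embeds in $G_2$. We conclude by Lemma~\ref{lem:central}.
\end{proof}

\begin{lem}\label{lem:sublinear}
For $n\in N$ of word length $r$ in $H$, we have $\ell(n)=o(r)$.
\end{lem}

\begin{proof}
Such an element lies in $\gamma K$ for some $\gamma\in\Gamma$ with $|\gamma|=O(r)$, and necessarily $\gamma\in\Gamma_0$. By Lemma~\ref{lem:uniform}, it therefore suffices to prove that the fundamental element $a\in G_1$ has drift zero. Suppose $\lambda(a)>0$.

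Let $f$ be given by Proposition~\ref{prop:f}, and choose $z\in M^+$ with $\|T_z\|<1$ on $L^2_0(X)$. As $X$ is compact, \eqref{eq:f} gives $\|f-T_z^if\|_\infty=O(i)$, while $\|T_z^if\|$ decays exponentially. Hence $\vol\{|f|>t\}$ decays exponentially in $t$. By \eqref{eq:f} again, there is $\varepsilon>0$ such that, for any constant $c_2$,
\begin{equation}\label{eq:rare}
\vol\{x\mid\ell(\alpha(a^m,x))\leq c_2\}=O(e^{-\varepsilon m}).
\end{equation}

Let $\Omega\subset G$ be compact, and let $\gamma=g_1a^mg_2\in\Lambda$ with $g_1,g_2\in\Omega$. The set $(C_0\cap a^{-m}C_0a^m)g_2x_0$ has volume $e^{-m\Delta(a)}\vol(B)$. On this set, $\alpha(a^m,\cdot)$ takes values in $F\gamma F$, for a finite set $F$ depending only on $\Omega$. So $\ell(\alpha(a^m,\cdot))$ is bounded on these sets, and they overlap with bounded multiplicity. By \eqref{eq:rare}, the set $\Lambda\cap\Omega a^m\Omega$ has $O(e^{m(\Delta(a)-\varepsilon)})$ elements.

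Thus the growth rate of $\Lambda$ on the Bruhat--Tits tree of $G_1$ is strictly smaller than that of $\Gamma_0$. By the cogrowth criterion \cite[Theorem~1.1]{CDS}, there is no $\Gamma_0$-invariant mean on $\Gamma_0/\Lambda=NK/K$. This contradicts Lemma~\ref{lem:amenable}.
\end{proof}

\subsection{Lifting a root group}

We finish by finding, above a unipotent element of $G_2$, an element which centralises $N$. The point is that high $p$-th powers act trivially on large balls of $N$.

\begin{proof}[Proof of Theorem~\ref{thm:rankone}]
Let $R$ be the locally elliptic radical of $N$, see \cite[\S4.D]{CH}. If $N=R$ then $N$ is compact, being compactly generated. We may thus divide by $R$, assume that $N$ has no non-trivial compact normal subgroup, and aim to show that $N=1$. Lemma~\ref{lem:sublinear} passes to this quotient. In this proof $|\cdot|$ is a word length on $H$.

Let $D_r$ be the subgroup of $K$ fixing all cosets $nK$ with $n\in N$ and $|n|\leq r$, and set
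\[
V_r=D_r\cap N=\bigcap_{n\in N,\ |n|\leq r}n(K\cap N)n\inv.
\]
The intersection of all $V_r$ is compact and normal in $N$, hence trivial. Given $h\in H$, there is thus $r_0$ with $V_{r_0}\leq h\inv Kh$. With $e=r_0+2|h|$, it follows that
\begin{equation}\label{eq:depth}
hV_{r+e}h\inv\leq V_r\qquad(r\geq0).
\end{equation}

Choose $y\in K$ which generates a pro-$p$ group and whose image $u\in G_2$ is a non-trivial unipotent element. By the Jacobson--Morozov theorem, there is $h\in H$ with $\pr(h)u^{p^2}\pr(h)\inv=u$. After replacing $y$ by a suitable $y^{p^i}$, we may assume that $y'=hy^{p^2}h\inv$ belongs to $K$. The orbit of $nK$ under $\la y\ra$ or $\la y'\ra$ has $p$-power size, at most $e^{\ell(n)}$. By Lemma~\ref{lem:sublinear}, both $y^{p^{2j}}$ and $y'^{p^{2j}}$ therefore belong to $D_{r_j}$, for a sequence with $r_j/j\to\infty$.

Set $y_j=h^jy^{p^{2j}}h^{-j}$. Then $\pr(y_j)=u$ and $y_{j+1}=h^jy'^{p^{2j}}h^{-j}$. By \eqref{eq:depth}, for large $j$,
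\[
y_j\inv y_{j+1}\in h^jV_{r_j}h^{-j}\leq V_{r_j-ej}.
\]
So $(y_j)$ converges to an element $y_\infty$ with $\pr(y_\infty)=u$.

Let $n\in N$ and $n_j=h^{-j}nh^j$, so that $|n_j|=O(j)$. Both $y^{p^{2j}}$ and its conjugate by $n_j$ lie in $D_{r_j-|n_j|}$. Hence the commutator of $y^{p^{2j}}$ and $n_j$ lies in $V_{r_j-|n_j|}$. By \eqref{eq:depth}, the commutator of $y_j$ and $n$ lies in $V_{r_j-O(j)}$, and tends to $1$. Thus $y_\infty$ centralises $N$. As $u$ has infinite order, Lemma~\ref{lem:central} gives $N=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Sarith}]
Let $\Lambda\leq\Gamma$ be infinite and commensurated. Let $S'$ consist of the Archimedean places and the places of $S$ at which $\Lambda$ is unbounded. It contains a non-Archimedean place, since $\Gamma$ is discrete in $G$. The group $\Gamma'=\Gamma\cap\bG(\mathcal O_{S'})$ is commensurable with $\bG(\mathcal O_{S'})$, and $\Lambda'=\Lambda\cap\Gamma'$ has finite index in $\Lambda$.

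If the ranks at the places of $S'$ add up to at least two, then $\Lambda'$ has finite index in $\Gamma'$ by Theorem~\ref{thm:unbounded}. Otherwise $\Lambda$ is unbounded in a single factor, of rank one, and $k$ is a number field. Choose a place $v\in S\setminus S'$ with $\bG(k_v)$ non-compact. Theorem~\ref{thm:rankone}, applied to $\Lambda'\leq\Gamma\cap\bG(\mathcal O_{S'\cup\{v\}})$, shows again that $\Lambda'$ has finite index in $\Gamma'$.
\end{proof}

\end{document}
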